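# Only finitely many CM curves of genus two have good reduction everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many genus two curves over $\overline{\mathbb Q}$ with CM Jacobian have potentially good reduction everywhere. There is no restriction on the CM algebra, its real subalgebra, or the endomorphism ring. This proves a conjecture of Habegger and Pazuki, and also the stronger statement that they raised as a question. Using the recent zero-free half-plane for Dirichlet $L$-functions, we show further that the number of bad primes tends to infinity.

## 1. Introduction

Let $\mathcal C/\overline{\mathbb Q}$ be a curve of genus two whose Jacobian $A$ has complex multiplication. Let $h$ be the stable Faltings height of $A$ and $K$ the centre of $\operatorname{End}(A)\otimes\mathbb Q$. Put $R=K\cap\operatorname{End}(A)$ and $\Delta=|\operatorname{disc}R|$. There are three types.

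- **I.** $A$ is simple, and $K$ is a quartic CM field that is not biquadratic.
- **II.** $K=K_1\times K_2$ is a product of two distinct imaginary quadratic fields.
- **III.** $K$ is imaginary quadratic, and $A$ is isogenous to the square of an elliptic curve.

Only finitely many curves have a given $\Delta$, by the theorems of Jordan–Zassenhaus, Narasimhan–Nori and Torelli.

The surface $A$ has potentially good reduction everywhere, but the stable reduction of $\mathcal C$ may consist of two elliptic curves meeting at a node $xy=t$. Fix embeddings $\overline{\mathbb Q}\subset\mathbb C_p$. Put $\theta_p=-\log|t|_p$, with $\theta_p=0$ if the stable reduction is smooth. Write $\mathbb E$ for the average over the Galois conjugates of $\mathcal C$, and set
$$b(\mathcal C)=\sum_p\mathbb E\,\theta_p .$$
Call $p$ *bad* if $\mathbb E\,\theta_p>0$.

**Previous results.** Habegger and Pazuki [HP] fix a real quadratic field $F$. They prove $\log\Delta\ll_F1+b(\mathcal C)$ when $\operatorname{End}(A)$ is the maximal order of a cyclic quartic field containing $F$. Frey, Le Fourn and Lorenzo García [FLL] made this explicit under GRH. These are the best lower bounds for $b(\mathcal C)$ that I know of. Upper bounds for the bad primes are in [GL, LRR].

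In [HP, §1] it is conjectured that only finitely many curves with CM by an order containing $\mathcal O_F$ have good reduction everywhere. The authors also ask whether finiteness, or at least Zariski non-density, holds without fixing $F$, and whether a finite set of bad primes can be allowed.

**Theorem 1.** There are absolute constants $c>0$ and $\Delta_0$ such that $b(\mathcal C)\ge ch\ge c^2\log\Delta$ whenever $\Delta\ge\Delta_0$. In particular, only finitely many genus two curves over $\overline{\mathbb Q}$ with CM Jacobian have potentially good reduction everywhere.

**Theorem 2.** Every curve of type III has a bad prime.

These two theorems are unconditional. The third uses the following statement, which is the main result of the recent preprint [OAI].

> **(Z)** No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.

**Theorem 3.** Granting (Z), every curve with $\Delta\ge\Delta_0$ has $\gg\log\Delta/\log\log\Delta$ bad primes. Hence, for every $n$, only finitely many CM curves of genus two have at most $n$ bad primes.

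Statement (Z) is used only in the last step of §7.

**Method.** We follow the strategy of Bilu–Habegger–Kühne [BHK] and Cai [Cai] for singular moduli. The height is large. A count of conjugates and a Liouville inequality show that the archimedean places cannot account for it, so the finite places must.

The new ingredients are a height bound and a matching Liouville inequality for all orders (§3), a count of short periods that is uniform in the field and the order (§4), a positivity argument for type III (§6), and a bound for the contribution of each prime (§7). For maximal orders and fixed $F$, the observation that a Liouville bound can narrowly beat the height bound is due to [FLL]. Theorem 3 is a uniform genus two analogue of the $S$-unit theorem of [HMR].

**Conventions.** The letters $c,C$ denote positive absolute constants that may change. Implied constants depend at most on $\varepsilon$ and on auxiliary exponents. Except in §6, $\Delta$ is large. We write $D_K$, $D_F$ for absolute discriminants.

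## 2. The basic inequality

Let $\tau=(\tau_{ij})$ be a Siegel-reduced period matrix of $A$, and put $Y=(y_{ij})=\operatorname{Im}\tau$. The columns $e_1,\dots,e_4$ of $(I,\tau)$ form a basis of the period lattice $\Lambda$. It carries the unimodular Riemann form $\langle\,,\rangle$ and the norm $|x|^2=\bar x^tY^{-1}x$. As $A$ is a Jacobian, $\tau_{12}\ne0$. Put $\theta_\infty=\log^+|\tau_{12}|^{-1}$.

Igusa's cusp form $\chi_{10}$ satisfies
$$10h=2b(\mathcal C)-\mathbb E\log\big(|\chi_{10}(\tau)|(\det Y)^5\big)+O(1),$$
$$|\chi_{10}(\tau)|\gg\min(1,|\tau_{12}|)^2e^{-2\pi(y_{11}+y_{22}-y_{12})};$$
see [HP, Theorem 4.5 and §5]. Since $0\le2y_{12}\le y_{11}\le y_{22}$, we have $|e_i|^{-2}\ge y_{ii}-y_{12}/2$ for $i=1,2$. Therefore
$$10h\le2b(\mathcal C)+2\,\mathbb E\,\theta_\infty+2\pi\,\mathbb E\big(|e_1|^{-2}+|e_2|^{-2}\big)+O(1).\tag{2.1}$$

Let $\pi_0$ be the projector of $\Lambda$ onto $\mathbb Ze_1+\mathbb Ze_3$ along $\mathbb Ze_2+\mathbb Ze_4$. A reduced basis is almost orthogonal, so $\pi_0$ has bounded operator norm. It differs by $O(|\tau_{12}|)$ from the orthogonal projector onto $\mathbb Ce_1$.

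**Notation for type II.** Let $E_i\subset A$ be the elliptic curve with CM by $K_i$. Put $\Delta_i=|\operatorname{disc}\operatorname{End}E_i|$, numbered so that $\Delta_1\le\Delta_2$. The polarisation has the same degree $N\ge2$ on both curves, and $N\operatorname{pr}_i\Lambda$ is the period lattice of $E_i$. Hence $N\mid\Delta$ and $\Delta\le N^8\Delta_1\Delta_2$.

Let $y(E)$ be the imaginary part of a reduced period of $E$. For a CM elliptic curve, $12h(E)=\mathbb E(2\pi y-6\log y)+O(1)$. The isogeny $E_1\times E_2\to A$ has degree $N^2$, so
$$2\pi\,\mathbb E\big(y(E_1)+y(E_2)\big)\le14(h+\log N)+O(1).\tag{2.2}$$

## 3. The height and a Liouville inequality

In types I and II, let $F\subset K$ be the subalgebra fixed by conjugation. Put $L(s)=\zeta_K(s)/\zeta_F(s)=L(s,\chi)$ and $q=D_K/D_F$. In type III put $L=(\zeta_K/\zeta)^2$ and $q=D_K^2$. Let $\rho$ run over the nontrivial zeros of $L$.

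Let $\Phi$ run over the Galois conjugates of the CM type of $A$. These are all four CM types in types I and II, and the two embeddings of $K$ in type III. Let $\pi_\Phi$ be the rank two projector of $\Lambda\otimes\overline{\mathbb Q}$ onto the $\Phi$-eigenspaces.

For a lattice $M\subset\Lambda\otimes\mathbb Q_p$, extend scalars to $\mathcal O_{\mathbb C_p}$ and define
$$g_p(M)=\operatorname{avg}_\Phi\log\operatorname{vol}(\pi_\Phi M)-\tfrac12\log\operatorname{vol}M=\tfrac12\operatorname{avg}_\Phi\log\|\wedge^2\pi_\Phi\|_M .$$
Volumes are absolute values of determinants in a $K$-eigenbasis. The two expressions agree because $\|\wedge^2\pi_\Phi\|_M$ is the ratio of the volumes of $\pi_\Phi M$ and $M\cap\pi_\Phi M$. This also shows that $\|\wedge^2\pi_\Phi\|_M\ge\|\pi_\Phi\|_M\ge1$. Put $g=\sum_pg_p(\Lambda_p)$.

**Proposition 3.1.** We have $g\le\sqrt5\,h+O(\log\log\Delta)$ and $g\ll\log\Delta\ll h$. Moreover $\sum_\rho\operatorname{Re}\frac1{1-\rho}\ll h$.

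*Proof.* Let $f$ be the exponent of $\mathcal O_K/R$. Put $\Lambda_0=\mathcal O_K\Lambda$, so that $f\Lambda_0\subset\Lambda$. Let $\phi:A\to A_0$ be the corresponding isogeny, and put $g_0=\sum_pg_p(\Lambda_{0,p})$.

*Step 1: $h-h(A_0)=g-g_0+O(\log\log\Delta)$.* Faltings' isogeny formula for $\phi^\vee$ and the invariance of the height under duality give
$$h-h(A_0)=\tfrac12\log\deg\phi+\sum_{p\mid f}\mathbb E\log\big|\det(\omega_{A^\vee}\to\omega_{A_0^\vee})\big|_p .$$
The Hodge–Tate map $T_pA\otimes\mathcal O_{\mathbb C_p}\to\omega_{A^\vee}\otimes\mathcal O_{\mathbb C_p}$ is functorial, and its cokernel is killed by $p^{2/(p-1)}$ [Fa, Theorem II.1.1; SW, §4.3]. After inverting $p$ it is one of the projections $\pi_\Phi$. Each $\Phi$ occurs equally often among the conjugates of $A$.

So the logarithm of the determinant is $\log\operatorname{vol}\pi_\Phi\Lambda_p-\log\operatorname{vol}\pi_\Phi\Lambda_{0,p}+O(p^{-1}\log p)$. Finally, $\sum_{p\mid f}p^{-1}\log p\ll\log\log\Delta$.

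*Step 2: $g\ge g_0-O(1)$.* Log-volume is modular on lattices, and $\pi_\Phi(M\cap M')\subset\pi_\Phi M\cap\pi_\Phi M'$. Hence
$$g_p(M+M')+g_p(M\cap M')\le g_p(M)+g_p(M').$$
(Rémond has used the analogous inequality for Faltings heights.) Among the lattices between $f\Lambda_{0,p}$ and $\Lambda_{0,p}$, there is therefore a largest minimiser $M$ of $g_p$.

The function $g_p$ is invariant under $K$-linear automorphisms, so $M$ is stable under $\mathcal O_{K,p}^\times$. For odd $p$ these units generate $\mathcal O_{K,p}$. Then $M\cong\Lambda_{0,p}$ as a module, and $g_p(M)=g_p(\Lambda_{0,p})$. For $p=2$ we have $2\mathcal O_KM\subset M$, which costs $O(1)$.

*Step 3: $g_0\le\frac14\log q$.* In type III there is equality by direct computation.

Otherwise take $M=\mathcal O_{K,p}=\mathcal O_{F,p}[z]$, which has volume $|D_K|_p^{1/2}$. Put $d=|D_F|_p^{1/2}$. For $\Phi=\{\varphi_1,\varphi_2\}$ we have $\operatorname{vol}\pi_\Phi M=\max(d,|\varphi_1z-\varphi_2z|_p)$. The coefficients of the two conjugates of the characteristic polynomial of $z$ over $F$ differ by at most $d$. So
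$$|\varphi_1z-\varphi_2z|_p\,|\varphi_1z-\bar\varphi_2z|_p\le d .$$
Thus $\operatorname{avg}_\Phi\log\operatorname{vol}\pi_\Phi M\le\frac12\log d$, and $g_p(M)\le-\frac14\log|q|_p$.

*Step 4: the maximal order.* We have
$$h(A_0)=-\tfrac12\tfrac{L'}{L}(0)-\tfrac14\log q+O(1)=\tfrac12\sum_\rho\operatorname{Re}\frac1{1-\rho}+O(1).$$
In types II and III this is the Chowla–Selberg formula. In type I it is the averaged Colmez formula [AGHM, YZ], since all four CM types are conjugate.

Let $\sigma_1=(1+\sqrt5)/2$ and $\rho'=1-\bar\rho$. Stechkin's inequality [Ste] states that
$$\operatorname{Re}\Big(\frac1{1-\rho}+\frac1{1-\rho'}\Big)\ge\frac1{\sqrt5}\operatorname{Re}\Big(\frac1{\sigma_1-\rho}+\frac1{\sigma_1-\rho'}\Big).$$
As $\sum_\rho\operatorname{Re}\frac1{\sigma_1-\rho}=\frac12\log q+O(1)$, we get $\sqrt5\,h(A_0)\ge\frac14\log q-O(1)$.

*Conclusion.* The four steps give
$$\sqrt5\,h\ge\max\big(g,\tfrac14\log q\big)-O(\log\log\Delta),\qquad h(A_0)\le h+O(\log\log\Delta).$$
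Each primitive idempotent of $K\otimes\mathbb C_p$ is a product of two projectors $\pi_\Phi$, so it has norm at most $e^{16g_p(\Lambda_p)}$ on $\Lambda_p$. Hence $\log f\le16g$. Since $\Delta\le f^8q^2$, we obtain $h\gg\log\Delta$. Finally $g\le g_0+2\log f\ll\log\Delta$. ∎

Mocz [Mo] proved a qualitative Northcott property within CM isogeny classes. Here the constant $\sqrt5$ matters.

**Proposition 3.2.** In types I and II, every conjugate of $\mathcal C$ has $2\theta_\infty\le4g+O(1)$.

*Proof.* The four numbers $\nu_\Phi=\operatorname{tr}\wedge^2(\pi_\Phi\pi_0)$ are permuted transitively by Galois. They satisfy $|\nu_\Phi|_p\le\|\wedge^2\pi_\Phi\|_{\Lambda_p}$. They also satisfy $|\nu_\Phi|\ll1$, because the $\pi_\Phi$ are orthogonal projectors over $\mathbb C$.

For the CM type of the given complex torus, identify the image of $\pi_\Phi$ with $\mathbb C^2$ through $(I,\tau)$. The inverse map is $z\mapsto(-\bar\tau u,u)$, where $u=(2iY)^{-1}z$. A $2\times2$ determinant now gives
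$$\nu_\Phi=\nu_{\bar\Phi}=-|\tau_{12}|^2/(4\det Y)\ne0 .$$
The product formula for the rational number $\prod_\Phi\nu_\Phi$ yields $1\ll|\tau_{12}|^4e^{8g}$. ∎

## 4. Counting short periods

In this section $A$ has type I or II. Identify $\Lambda\otimes\mathbb Q$ with $K$. Choose orthonormal coordinates $\Lambda\otimes\mathbb R=\mathbb C^2$ that diagonalise $K$. Call a vector *regular* if both its coordinates are nonzero. In type I every nonzero period is regular. Let $\lambda$ be the minimum of $|x|^2$ over regular $x\in\Lambda$.

**Proposition 4.1.** $\mathbb E\,\lambda^{-1}\ll h(\log\Delta)^{-2/3}$.

Let $S$ be the set of primes dividing $2\Delta$. A subscript $S$ denotes completion at $S$, and $L^S$ omits the Euler factors at $S$. We use freely that $C^{|S|}\ll\Delta^\varepsilon$, and that only $O(\Delta^\varepsilon)$ integers up to $\Delta^C$ are composed of primes in $S$.

Put $B=h/\log\Delta\gg1$. We claim that
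$$\prod_{N\mathfrak p\le\Delta,\ \mathfrak p\nmid2\Delta}\Big(1+\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big)\ll B\,L^S(1).\tag{4.1}$$
It suffices to show $L(\sigma)\ll BL(1)$ for $\sigma=1+1/\log\Delta$. The zeros of $L$ are zeros of the zeta function of $K$ or of $K_1K_2$. So all of them, except possibly one real zero $\rho_0$, have $|1-\rho|\gg1/\log\Delta$ [St, Lemma 3]. On $[1,\sigma]$ these contribute $\ll\sum_\rho\operatorname{Re}\frac1{\sigma-\rho}\ll\log\Delta$ to $L'/L$. The zero $\rho_0$ contributes a factor $(\sigma-\rho_0)/(1-\rho_0)$ to $L(\sigma)/L(1)$, and this is $\ll B$ by Proposition 3.1. In type II the same proof gives (4.1) for each Dirichlet factor of $L$.

### 4.1. A mass formula

Consider the tori $U=\{x\in K^\times:x\bar x=1\}$ and $T=\{x\in K^\times:x\bar x\in\mathbb G_m\}$. Let $K^*$ be the reflex field and $F^*$ its real quadratic subfield. By the main theorem of complex multiplication, $\operatorname{Gal}(\overline{\mathbb Q}/K^*)$ acts by $\Lambda\mapsto t\Lambda$, where $t\in T(\mathbb A_f)$ runs over the reflex norms.

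The four CM types generate the cocharacter group of $T$, with the single relation $\Phi+\bar\Phi=\Phi'+\bar\Phi'$. So the reflex norm is surjective onto $T$, and its kernel is the norm one torus of $F^*$. Its cokernel in $T(\mathbb Q)\backslash T(\mathbb A_f)$ therefore embeds in $\mathbb A^\times/\mathbb Q^\times N\mathbb A_{F^*}^\times$, which has order 2.

Consequently, the average of a nonnegative function over a $\operatorname{Gal}(\overline{\mathbb Q}/K^*)$-orbit is at most twice its average over the $T(\mathbb A_f)$-orbit. The latter is an average of $U(\mathbb A_f)$-averages, all with the same order $R$.

Let $K^-=\{\alpha:\bar\alpha=-\alpha\}$. An element $\alpha\in K^-$ acts on $\mathbb C^2$ as $(ia_1,ia_2)$, and we identify it with $(a_1,a_2)\in\mathbb R^2$. With the appropriate sign convention,
$$\langle\alpha x,x\rangle=\alpha\cdot\eta(x),\qquad\eta(x)=(|x_1|^2,|x_2|^2).$$
Let $\Gamma=R\cap K^-$, a lattice of covolume $V\le\Delta^C$. Then $\eta(\Lambda)$ lies in the dual lattice $\Gamma^\vee$. A regular $\alpha\in\Gamma$ generates $K$, so $\Delta\le|\operatorname{disc}\mathbb Z[\alpha]|$. Hence
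$$|\alpha|\gg\Delta^{1/12}.\tag{4.2}$$

Let $\delta_p$ be the density of the image of Haar measure under $\eta:\Lambda_p\to\Gamma_p^\vee$, both groups having volume 1. It is locally constant on regular vectors and invariant under $(\mathbb Z_p^\times)^2$. Put $\delta=\prod_{p\in S}\delta_p$.

Away from $S$, the lattice $\Gamma^\vee$ is an invertible $\mathcal O_F$-module. So a regular $\eta\in\Gamma^\vee$ defines an ideal $\mathfrak n(\eta)$ prime to $S$, of norm at most $\Delta^C$ if $|\eta|\ll1$. For $p\notin S$, the product $L_p(1)\delta_p(\eta)$ is the $p$-factor of $r(\mathfrak n(\eta))$, where $r(\mathfrak n)=\sum_{\mathfrak d\mid\mathfrak n}\chi(\mathfrak d)$.

For bounded $\Omega\subset\mathbb R^2$, let $n(\Omega)$ be the average, over $u\in U(\mathbb Q)\backslash U(\mathbb A_f)$, of the number of regular $x\in u\Lambda$ with $\eta(x)\in\Omega$. The regular fibres of $\eta$ are $U$-torsors with invariant form $dx/d\eta$, and the real density is $\pi^2/V$. Unfolding and Hasse's norm theorem give
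$$n(\Omega)=\frac{\pi^2}{\operatorname{Tam}(U)\,V\,L^S(1)}\sum_{\substack{\eta\in\Gamma^\vee\cap\Omega\\ \eta_1,\eta_2>0}}\delta(\eta)\,r(\mathfrak n(\eta)).\tag{4.3}$$
The Tamagawa number $\operatorname{Tam}(U)$ is 2 or 4.

Let $\psi_p$ be the standard character of $\mathbb Q_p/\mathbb Z_p$. Define
$$G_p(\alpha)=\int_{\Lambda_p}\psi_p(\langle\alpha x,x\rangle)\,dx,\qquad G=\prod_{p\in S}G_p .$$
Let $s_1\ge\dots\ge s_4$ be the absolute values of the elementary divisors of $\alpha$ on $\Lambda_p$. Squaring the integral gives
$$|G_p(\alpha)|\le\prod_i\max(1,|2|_ps_i)^{-1/2}.\tag{4.4}$$

### 4.2. A bound that loses $\Delta^\varepsilon$

**Lemma 4.2.** Let $\Omega$ be any rectangle centred at 0, with sides $t_1\le t_2\ll1$. Then
$$n(\Omega)\ll B\Delta^\varepsilon(t_1t_2+t_2\Delta^{-c}).$$

*Proof.* Write $\eta=m\eta_0$ with $\eta_0$ primitive and regular. Let $\alpha_0\in\Gamma$ be primitive and orthogonal to $\eta_0$. It is regular, and $|\alpha_0|=V|\eta_0|$. Let $d$ be the $S$-part of the gcd of the $2\times2$ minors of $\alpha_0$ on $\Lambda$. Since $\alpha_0$ is primitive, $d^3\mid\det\alpha_0$. So $d^{1/2}\le|\alpha_0|^{2/3}$.

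The function $\delta_p$ is constant on a neighbourhood of $(\mathbb Z_p^\times)^2m\eta_0$. For large $k$ this gives
$$\tfrac18|m|_p\,\delta_p(m\eta_0)\le p^k\operatorname{vol}\{x\in\Lambda_p:p^k\mid\langle\alpha_0x,x\rangle\}\le\int_{\mathbb Q_p}|G_p(a\alpha_0)|\,da .$$
By (4.4), the integral is $\ll(1+v_p(\det\alpha_0))\,|d|_p^{-1/2}$. Hence $\delta(m\eta_0)\ll\Delta^\varepsilon m_Sd^{1/2}$, where $m_S$ is the $S$-part of $m$.

Let $\|\cdot\|$ be the norm with unit ball $\Omega$. Summing over $m\le1/\|\eta_0\|$ and using (4.1) and (4.3), we obtain
$$n(\Omega)\ll B\Delta^\varepsilon\sum_{\eta_0\in\Omega}\frac{d^{1/2}}{V\|\eta_0\|}.$$

The symmetric forms $\langle\alpha x,y\rangle$, for $\alpha\in\Gamma$, span a plane modulo every prime $p$. A plane of symmetric matrices contains one of rank at least 2. So some $2\times2$ minor is a binary quadratic form in $\alpha$ that is nonzero modulo $p$. Factoring it over $\mathcal O_{\mathbb C_p}$ shows that its zeros modulo $p^k$ lie in two sublattices of index at least $p^{k/2}$. For fixed $d$, the vectors $\eta_0$ therefore lie in $O(\Delta^\varepsilon)$ sublattices of index at least $d^{1/2}$.

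Fix $d$, such a sublattice, and a range $X/2<\|\eta_0\|\le X\le1$. There are $O(\Delta^\varepsilon)$ choices. The number of primitive $\eta_0$ in question is $\ll1+X^2t_1t_2Vd^{-1/2}$. If the second term dominates, they contribute $\ll t_1t_2$. Otherwise there are $O(1)$ of them. By (4.2), each contributes $\ll t_2d^{1/2}/|\alpha_0|\le t_2|\alpha_0|^{-1/3}\ll t_2\Delta^{-c}$. ∎

### 4.3. Distribution in residue classes

For large rectangles the factor $\Delta^\varepsilon$ must be removed. Call a function $w$ *$Z$-smooth* if it has compact support in $(0,4)$ and $w^{(j)}\ll_jZ^{j+1}$ for all $j\ge0$. Let $W=w_1\otimes w_2$ with both factors $Z$-smooth. Let $\mathfrak d$ be an ideal prime to $S$ with $N\mathfrak d\le Z$.

The function $G$ is the Fourier transform of $\delta$, and $\delta$ is locally constant at each of the finitely many $\eta\in\Gamma^\vee\cap\operatorname{supp}W$. With $\mathcal O_K^-=\mathcal O_K\cap K^-$, Poisson summation gives, for all large $k$,
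$$\frac1V\sum_{\mathfrak d\mid\mathfrak n(\eta)}\delta(\eta)W(\eta)=\frac1{N\mathfrak d}\sum_{\alpha\in(2\Delta)^{-k}\mathfrak d^{-1}\mathcal O_K^-}G(\alpha)\widehat W(\alpha).\tag{4.5}$$

**Lemma 4.3.** The regular $\alpha$ contribute $O(Z^C\Delta^{-c})$ to (4.5). In type II, the nonzero $\alpha\in K_i$ contribute $O(Z^C\Delta^\varepsilon(N\Delta_i)^{-c})$.

*Proof.* Group the regular $\alpha$ into *shells* according to the class $\alpha\mathcal O_{F,S}^\times$. Fix a shell, with contribution $\Sigma$, and an element $\alpha_0$ of it. Put
$$D_\pm=\prod_{p\in S}\ \prod_{\varphi:K\to\mathbb C_p}\max(1,|\varphi\alpha_0|_p^{\pm1})^{1/2},\qquad X=D_+/D_- .$$
We shall prove the three bounds
$$\Sigma\ll Z^C/D_-,\qquad\Sigma\ll Z^CX\Delta^{-c},\qquad\Sigma\ll Z^C\Delta^\varepsilon X^{-c}.\tag{4.6}$$
A weighted geometric mean of them gives $\Sigma\ll Z^C(\Delta D_+D_-)^{-c}$. The sum of $(D_+D_-)^{-c}$ over all shells is at most $C^{|S|}$, so the first assertion follows.

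The shell lies in the $\mathcal O_F$-lattice $\mathfrak a$ that equals $\alpha_0\mathcal O_F$ at $S$ and $\mathfrak d^{-1}\mathcal O_K^-$ elsewhere. Its covolume is $\sqrt{D_F}/(XN\mathfrak d)$, and its regular elements have $|a_1a_2|\ge1/(XN\mathfrak d)$. Count regular points in discs, distinguishing whether or not they are collinear. For a sublattice $\mathfrak a'\subset\mathfrak a$ of index $J$, this gives
$$\sum_{\alpha\in\mathfrak a'\text{ regular}}(1+|\alpha|)\,|\widehat W(\alpha)|\ll Z^C\min\Big(X,\ \frac X{J\sqrt{D_F}}+X^{1/2}\Big).\tag{4.7}$$

By (4.4), $G(\alpha)\ll1/D_+$, which gives the first bound in (4.6). If $m$ is the denominator of $\alpha$ relative to $\Gamma_S$, then also $G(\alpha)\ll m^{-1/2}$. By (4.2), $mZ|\alpha|\gg\Delta^{1/12}$. This gives the second bound.

For the third we may assume $X\ge1$. Apply Weil's formula for the Fourier transform of a quadratic character [We] to the self-dual lattice $\Lambda_S$. It gives
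$$G(\alpha)=\gamma\,X^{-1}\chi_S(\alpha/\alpha_0)\,G(\alpha^*),\qquad\alpha^*=1/(4\alpha).$$
Here $\gamma\ll1$ is constant on the shell, and $\chi_S$ is the product of the local components of $\chi$ above $S$.

Let $Q=X^\kappa$, with $\kappa>0$ small. By (4.4) and (4.7), the terms in which $\alpha^*$ has denominator $m>Q$ relative to $\Gamma_S$ contribute $O(Z^CQ^{-1/2})$.

Write $\alpha=a\alpha_0$, and let $a'$ be the conjugate of $a$ over $\mathbb Q$. Then $\alpha^*=a'\alpha_0^*/(aa')$, and $aa'\in\mathbb Z_S^\times$. So $m\alpha^*\in\Gamma_S$ is equivalent to the *linear* condition $ma'\alpha_0^*\in\Gamma_S$. This defines a sublattice of $\mathfrak a$, say of index $J_m$. If $D_F>Q$, or if $J_m>Q^2$ for all $m\le Q$, then (4.7) gives $\Sigma\ll Z^C(Q^{-1/2}+QX^{-1/2})$, as required.

In the remaining case $D_F\le Q$, and $n\mathcal O_{F,S}\alpha_0^*\subset\Gamma_S$ for some $n\le Q^3$ composed of primes in $S$. Then $G(\alpha^*)$ depends only on $a$ modulo $n$. Moreover $n\alpha_0^*$ is integral at $S$ and generates $K$ over $F$. So the conductor of $\chi$ has norm $\ll n^4X^2$.

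Expand $G(\alpha^*)$ in characters of $(\mathcal O_F/n)^\times$. This writes $X\Sigma$ as a combination, with bounded coefficients, of at most $n^2$ sums
$$\sum_{a\alpha_0\in\text{shell}}\xi(a)\widehat W(a\alpha_0),\tag{4.8}$$
where $\xi$ is a character of $\mathcal O_{F,S}^\times$ whose conductor has norm $\ll Q^CX^2$.

Apply Fourier inversion on the idele class group of $F$. It expresses (4.8) as a sum over the Hecke characters $\omega$ that restrict to $\xi^{-1}$ on $\widehat{\mathcal O}_F^\times$. Each term is a bounded multiple of an integral of $(XN\mathfrak d)^sL^S(s,\omega)$ against the Mellin transforms of $\widehat w_1$ and $\widehat w_2$. Up to twists by $|\cdot|^{it}$, there are $O(D_FH)$ such $\omega$ with archimedean parameter at most $H\ge1$.

Move the contour to $\operatorname{Re}s=1/2$. There is no residue at $s=1$, because $\int\widehat w_i=w_i(0)=0$. Each Mellin transform at $\frac12+it$ is $\ll Z^C(1+|t|)^{-10}$.

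Michel and Venkatesh [MV, Theorem 1.1] prove $L(\frac12,\pi)\ll\operatorname{Cond}(\pi)^{1/4-c_0}$ for automorphic $\pi$ on $\mathrm{GL}_1$ or $\mathrm{GL}_2$ over $\mathbb Q$. Here $\operatorname{Cond}$ is the analytic conductor and $c_0>0$ is absolute. Applied to the automorphic induction of $\omega|\cdot|^{it}$, this bounds (4.8) by
$$(ZQ)^C\Delta^\varepsilon X^{1/2}(X^2)^{1/4-c_0}.$$
If $F=\mathbb Q\times\mathbb Q$, then (4.8) is a product of two sums over $\mathbb Q$, treated in the same way. For small $\kappa$ we obtain the third bound in (4.6).

For $\alpha\in K_i$ we have $G(\alpha)=G^{(i)}(\alpha/N)$. Here $G^{(i)}$ belongs to the unimodular binary lattice $(\operatorname{pr}_i\Lambda,N\langle\,,\rangle)$. Repeat the argument for this lattice, with $F=\mathbb Q$ and test function $\widehat w_i(N\,\cdot)$. The bounds (4.6) become
$$Z^C/(ND_-),\qquad Z^CX\Delta_i^{-c},\qquad Z^C\Delta^\varepsilon X^{-c}.$$
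Their geometric mean gives the second assertion. ∎

### 4.4. A sieve bound

The next lemma is the method of Erdős and Shiu [Sh]. It applies to ideals of $F$, and in type II also to either factor $\mathbb Q$. All ideals are prime to $S$.

**Lemma 4.4.** Let $a(\mathfrak n)\ge0$ be supported on $N\mathfrak n\le\Delta^C$. Suppose that $\sum_{\mathfrak d\mid\mathfrak n}a(\mathfrak n)=M/N\mathfrak d+O(\Delta^{-c})$ whenever $N\mathfrak d\le\Delta^c$. Then, for some $c'>0$,
$$\sum_{\mathfrak n}a(\mathfrak n)r(\mathfrak n)\ll M\prod_{N\mathfrak p\le\Delta}\Big(1+\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big)+\Delta^{-c'}.$$

*Proof.* Let $z$ be a power of $\Delta$ small enough that all remainder terms below total $O(\Delta^{-c'})$. Order the exact prime power factors of $\mathfrak n$ by the norm of the prime. Let $\mathfrak b$ be the longest initial product with $N\mathfrak b\le z$. Let $P$ be the norm of the next prime, or $\infty$ if there is none.

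Two cases are negligible, because $r(\mathfrak n)\ll\Delta^\varepsilon$.

- If $P\le z^{1/2}$ and $N\mathfrak b\le z^{1/2}$, then $\mathfrak n$ has a divisor $\mathfrak p^j$ with $j\ge2$ and norm in $(z^{1/2},z]$. These $\mathfrak n$ have mass $\ll Mz^{-1/4}$.
- If $P\le(\log\Delta)^2$ and $N\mathfrak b>z^{1/2}$, Rankin's trick with exponent $1/4$ gives mass $\ll Mz^{-1/8}\Delta^\varepsilon$.

In the other cases put $s=1$ if $P>z^{1/2}$, and otherwise define $s\ge2$ by $z^{1/(s+1)}<P\le z^{1/s}$. Then $s\ll\log z/\log\log\Delta$ and $r(\mathfrak n)\le C^sr(\mathfrak b)$. For fixed $s$ and $\mathfrak b$, an upper bound sieve of dimension 2 bounds the mass by
$$\ll\frac{s^2M}{N\mathfrak b}\prod_{N\mathfrak p\le z}\Big(1-\frac1{N\mathfrak p}\Big).$$

If $s\ge2$, then $N\mathfrak b>z^{1/2}$ and all primes of $\mathfrak b$ have norm at most $z^{1/s}$. For any fixed $H$, Rankin's trick with exponent $Hs/\log z$ gives
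$$\sum_{\mathfrak b}\frac{r(\mathfrak b)}{N\mathfrak b}\ll_He^{-Hs/2}\prod_{N\mathfrak p\le z}\Big(1+\frac{r(\mathfrak p)}{N\mathfrak p}\Big).$$
This also holds for $s=1$. Take $e^{H/2}>2C$, sum over $s$, and use $r(\mathfrak p)=1+\chi(\mathfrak p)$. ∎

### 4.5. Proof of Proposition 4.1

Let $P(t)$ be the proportion of conjugates with $\lambda\le t$. By (4.2) it vanishes for $t<\Delta^{-C}$. We claim that, for $t\le1$,
$$P(t)\ll Bh^{1/2}t^{3/2}+Bt\Delta^{-c}.\tag{4.9}$$
Since also $P\le1$, the claim gives
$$\mathbb E\,\lambda^{-1}=\int_0^\infty P(1/y)\,dy\ll(Bh^{1/2})^{2/3}+B\Delta^{-c}\log\Delta\ll h(\log\Delta)^{-2/3}.$$

To prove (4.9), we bound $n([0,t]^2)$ and apply §4.1. Fix a small $\kappa_1>0$, and then a much smaller $\kappa>0$. Lemma 4.2 suffices if $t\le\Delta^{-\kappa}$. For larger $t$, it bounds the contribution of the strips $\min(\eta_1,\eta_2)\le\Delta^{-\kappa}$ by $O(Bt\Delta^{-c})$. It remains to treat $[\Delta^{-\kappa},t]^2$.

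*Case 1: type I, or type II with $N\Delta_1\ge\Delta^{\kappa_1}$.* Cover the square by dyadic boxes $[t_1,2t_1]\times[t_2,2t_2]$, each majorised by a smooth $W\ge0$. By Lemma 4.3, only $\alpha=0$ matters in (4.5), with a power saving, for $N\mathfrak d$ up to a small power of $\Delta$.

Lemma 4.4, (4.1) and (4.3) bound the count in each box by $O(B(t_1t_2+\Delta^{-c_1}))$, with $c_1$ independent of $\kappa$. Summing over the boxes and taking $\kappa<c_1/2$ gives $O(Bt^2+Bt\Delta^{-c})$.

*Case 2: type II with $N\Delta_1<\Delta^{\kappa_1}$.* The first coordinates of $\Gamma^\vee$ lie in $(N\sqrt{\Delta_1})^{-1}\mathbb Z$. Write $r(\mathfrak n(\eta))=r_1(\eta_1)r_2(\eta_2)$ and $L=L_1L_2$. Choose a $\Delta^{\kappa_1}$-smooth $w_1\ge0$ that equals $r_1(\eta_1)\mathbf 1_{0<\eta_1\le t}$ at these first coordinates. Let $w_2$ majorise $[t_2,2t_2]$, and take $\mathfrak d=(1,d)$.

Since $N\Delta_2\ge\Delta^{1/8}$, Lemma 4.3 shows that only $\alpha\in K_1$ matter in (4.5). They contribute $M/d$, where
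$$M=\widehat w_2(0)\sum_{\alpha\in K_1}G(\alpha)\widehat w_1(a_1).$$
Evaluate this sum by (4.5) and (4.3) for the binary lattice $(\operatorname{pr}_1\Lambda,N\langle\,,\rangle)$. We obtain
$$M\ll\frac{t_2L_1^S(1)}N\operatorname{avg}_u\#\{0\ne x\in\operatorname{pr}_1(u\Lambda):|x|^2\le t\}\ll t_2\,t^{1/2}L_1^S(1)\operatorname{avg}_uy(E_1)^{1/2}.$$
The last step holds because the number of lattice points is $\ll Nt+(Nt\,y(E_1))^{1/2}$.

Apply Lemma 4.4 in the second coordinate, use (4.1) for $L_2$, and sum over $t_2$. The count is $\ll Bt^{3/2}\operatorname{avg}_uy(E_1)^{1/2}+Bt\Delta^{-c}$.

A $T(\mathbb A_f)$-orbit consists of at most two Galois orbits over $K^*$, and all elliptic curves with a given CM order are conjugate. So the average of $y(E_1)^{1/2}$ over it is $\ll(\mathbb E\,y(E_1))^{1/2}\ll h^{1/2}$, by (2.2). This proves (4.9). ∎

## 5. Proof of Theorem 1 in types I and II

By Propositions 3.1 and 3.2,
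$$2\,\mathbb E\,\theta_\infty\le(4\sqrt5+o(1))h,\qquad4\sqrt5<8.95 .$$

In type I, the periods $e_1,e_2$ are regular. So (2.1) and Proposition 4.1 give $2b(\mathcal C)\ge(1.05-o(1))h$.

In type II, a nonzero period in $K_i$ has $|x|^{-2}\le y(E_i)/N$. As $\langle e_1,e_2\rangle=0$, the periods $e_1,e_2$ cannot lie in the same $K_i$. By (2.2) and Proposition 4.1,
$$2\pi\,\mathbb E\big(|e_1|^{-2}+|e_2|^{-2}\big)\le(14/N+o(1))h .$$
If $N\ge14$, then (2.1) gives $2b(\mathcal C)\ge(0.05-o(1))h$. If $2\le N<14$, it suffices to prove $\mathbb E\,\theta_\infty=o(h)$, for then $2b(\mathcal C)\ge(3-o(1))h$.

Fix $\kappa>0$ and consider a conjugate with $|\tau_{12}|\le\Delta^{-\kappa}$. Then $e_1$ is regular. Otherwise $\mathbb Ce_1$ would contain a period $m_1e_1+m_2e_2+Ne_3+m_4e_4$. The resulting equation $m_2+N\tau_{12}+m_4\tau_{22}=0$ forces $m_4=m_2=0$, and hence $\tau_{12}=0$.

With $\eta=\eta(e_1)$, the description of $\pi_0$ in §2 gives
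$$\frac{2\eta_1}{\eta_1+\eta_2}+O(\Delta^{-\kappa})=\operatorname{tr}(\operatorname{pr}_1\pi_0)\in\tfrac1N\mathbb Z .$$
So $\eta(e_1)$ lies in one of $O(1)$ fixed centred rectangles with sides $O(\Delta^{-\kappa})$ and $O(1)$. By Lemma 4.2, such conjugates have proportion $\ll B\Delta^\varepsilon(\Delta^{-\kappa}+\Delta^{-c})$. Every conjugate has $\theta_\infty\ll\log\Delta$. Hence $\mathbb E\,\theta_\infty\le\kappa\log\Delta+o(h)$. Since $\kappa$ is arbitrary and $h\gg\log\Delta$, we are done. ∎

## 6. Type III

Here positivity replaces counting, as in Li's treatment of singular units [Li].

Choose a number field $k$ over which $\mathcal C$ is semistable, and over which a Weierstrass point and all endomorphisms of $A$ are defined. Let $\omega_a^2$ be Zhang's admissible self-intersection.

For $\sigma:k\to\mathbb C$, choose holomorphic forms with $i\int\omega_m\wedge\bar\omega_n=\delta_{mn}$. Let $\mu$ be the Arakelov measure. Let $\phi_l$ be the real orthonormal eigenfunctions satisfying $\frac1{\pi i}\partial\bar\partial\phi_l=\lambda_l\phi_l\mu$ with $\lambda_l>0$. Put $a^l_{mn}=i\int\phi_l\,\omega_m\wedge\bar\omega_n$. Each $a^l$ is a traceless Hermitian matrix.

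Zhang's invariant $\varphi_\sigma$ is the integral of the Arakelov Green function against the square of the curvature form of the diagonal. With our normalisation it equals $\sum_l2\lambda_l^{-1}\operatorname{tr}((a^l)^2)$. At a finite place of compact type, the invariant equals the thickness of the node. Zhang's formula for hyperelliptic curves [Zh, §§1.3–1.4] therefore reads
$$\tfrac52\,\omega_a^2=\sum_\sigma\varphi_\sigma+[k:\mathbb Q]\,b(\mathcal C).\tag{6.1}$$

**Proposition 6.1.** In type III, $b(\mathcal C)\ge\omega_a^2/[k:\mathbb Q]$.

*Proof.* Embed $\mathcal C$ in $A$ by the Weierstrass point. This extends to a map from the regular model to the abelian scheme $\mathcal A/\mathcal O_k$. For a Rosati-symmetric endomorphism $v$, let $\bar L_v$ be the pullback of the canonically metrised Poincaré bundle under $(1,v)$. Let $\bar M_v$ be its pullback to the regular model. The bundle $L_1$ is twice the principal polarisation, and $\bar M_1^2=2\omega_a^2$ [Yu, §1.2].

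The closure of $\mathcal C$ in $\mathcal A$ is the divisor of a section of a symmetric cubical bundle twisted by a bundle from the base. Triple intersections of symmetric cubical bundles vanish, as one sees by pulling back under $[2]$. Also, $c_1(\bar L_v)^2$ is $(L_v^2)$ times the Haar probability measure. The restriction formula for arithmetic intersections thus shows that $\bar M_v^2$ is $(L_v^2)$ times a number independent of $v$.

If $v$ is traceless, then $v^2$ is a scalar $Q(v)\ge0$ and $(L_v^2)=-Q(v)(L_1^2)$. Hence
$$-\bar M_v^2=2Q(v)\,\omega_a^2 .$$
For such $v$ the bundle $M_v$ has degree zero. Its curvature is $2i\sum v_{nm}\,\omega_m\wedge\bar\omega_n$, where $(v_{nm})$ is the Hermitian matrix of $v$. With flat metrics its self-intersection would be at most 0, by the arithmetic Hodge index theorem. Changing to the actual metrics subtracts the Dirichlet energies of the potentials. So
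$$2Q(v)\,\omega_a^2\ge\sum_\sigma\sum_l4\lambda_l^{-1}\big(\operatorname{tr}(va^l)\big)^2 .$$

In type III the traceless symmetric endomorphisms have rank 3. At every $\sigma$ they span all traceless Hermitian matrices. Divide by $Q(v)$ and sum over a $Q$-orthogonal rational basis. Since $\sum_v(\operatorname{tr}va)^2/Q(v)=2\operatorname{tr}(a^2)$, we get $6\omega_a^2\ge4\sum_\sigma\varphi_\sigma$. Insert this in (6.1). ∎

Yuan [Yu, Theorem 1.4] proves that $\omega_a^2/[k:\mathbb Q]\ge c\max(h,1)$ for all curves of genus two. This gives Theorem 2 and, with Proposition 3.1, completes the proof of Theorem 1. ∎

## 7. The contribution of one prime

Theorem 3 follows from Theorem 1 and the next proposition. The use of small split primes to realise Galois conjugation by small isogenies goes back to Edixhoven's work on the André–Oort conjecture.

**Proposition 7.1.** Granting (Z), we have $\mathbb E\,\theta_p\ll\log\log\Delta$, uniformly in $p$.

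*Proof.* Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$. Fix $s\ge20$ and let $I=\{x\in\mathcal O:|x|_p\le e^{-s}\}$. Call a conjugate *close* if it has $\theta_p\ge s$.

*Step 1: a lattice of endomorphisms.* For any conjugate $A$, let $\mathcal L$ be the lattice of traceless Rosati-symmetric endomorphisms of $A\bmod I$. The form $(u,v)=\operatorname{tr}(uv)$ on $\mathcal L$ is integral and positive definite.

The ideal $I$ has topologically nilpotent divided powers. So endomorphisms modulo $I$ act on $H_1^{\rm dR}(A/\mathcal O)$ and preserve the Hodge filtration modulo $I$. By Grothendieck–Messing theory, those that preserve it exactly lift to $A$.

Thus $\mathcal L\otimes\mathbb C_p$ embeds isometrically in the five-dimensional space $\mathbb V$ of traceless self-adjoint endomorphisms of $H_1^{\rm dR}\otimes\mathbb C_p$. Let $w\in\mathbb V$ have operator norm 1, with kernel and image equal to the Hodge subspace. Then $|(v,w)|_p\le e^{-s}$ for all $v\in\mathcal L$. Cramer's rule gives:

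> $(*)$ If $w$ lies in the $\mathbb C_p$-span of linearly independent vectors of $\mathcal L$, their Gram determinant has $p$-adic absolute value at most $e^{-s}$. It is therefore at least $e^s$.

Choose $\beta\in R$ that generates $K$, with $\bar\beta=-\beta$ and all conjugates at most $\Delta^C$ in absolute value. The skew operator $\partial=[\beta,\cdot\,]$ preserves $\mathcal L$. If $\beta$ has eigenvalues $\pm\beta_1,\pm\beta_2$, then $\partial$ has eigenvalues $0,\pm\beta_1\pm\beta_2$ on $\mathbb V$. The nonzero ones are simple and form one Galois orbit. Its size is $m=4$ in types I and II, and $m=2$ in type III. The vector $w$ is an eigenvector for one of them.

For $u\in\mathcal L$ with $\partial u\ne0$, the vectors $\partial u,\dots,\partial^mu$ therefore form a basis of $\partial\mathbb V$, which contains $w$. Their Gram determinant $\mathcal G(u)$ is a positive integer, and $\mathcal G(u)\le(\Delta\,(u,u))^C$.

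If $A$ is close, then $A\bmod I$ is a polarised product. So $\mathcal L$ contains the involution $e=(1,-1)$, with $(e,e)=4$. We have $\partial e\ne0$. Otherwise the idempotent $(1+e)/2$ would commute with $K$, preserve the Hodge filtration, and lift, making $A$ a polarised product. Now $(*)$ applied to $\mathcal G(e)$ shows that close conjugates exist only if $s\ll\log\Delta$. We assume this from now on.

*Step 2: isogenous conjugates.* Work within one orbit of $\operatorname{Gal}(\overline{\mathbb Q}/K^*)$, where $K^*$ is the reflex field. Put $X=\exp(s/20)$. Let $\mathcal P$ be the set of primes $\ell\le X$, with $\ell\nmid2p\Delta$, that have a prime of degree one in $K^*$.

For $\ell\in\mathcal P$, the main theorem of complex multiplication gives a permutation $A\mapsto A_\ell$ of the orbit and isogenies $A\to A_\ell$ that multiply the polarisation by $\ell$. Moreover,
$$T_\ell A=T^+\oplus T^-,\qquad T_\ell A_\ell=\ell^{-1}T^+\oplus T^-,$$
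where $T^\pm$ are Lagrangians belonging to complementary CM types.

Let $w_\ell$ generate the self-adjoint maps $T^-\to T^+$. It is an eigenvector of $\partial$ with nonzero eigenvalue. For $u\in\mathcal L$ with $\partial u\ne0$,
$$\ell\mid(u,w_\ell)\ \Longrightarrow\ \ell\mid\mathcal G(u).\tag{7.1}$$
Indeed, if $\ell\nmid\mathcal G(u)$, the $\partial^ju$ span a unimodular $\mathbb Z_\ell$-lattice. It contains $w_\ell$ as a primitive vector. So the numbers $(\partial^ju,w_\ell)$, which are multiples of $(u,w_\ell)$, are not all divisible by $\ell$.

*Step 3: for fixed $A$, only $O(\log\Delta)$ of the $A_\ell$ are close.* If $A_\ell$ is close, pull its involution back to $v_\ell\in\ell^{-1}\mathcal L$. Then $(v_\ell,v_\ell)=4$ and $\partial v_\ell\ne0$. Since $v_\ell$ preserves $\ell^{-1}T^+\oplus T^-$, its block form shows that one of the following holds:

1. $v_\ell\in\mathcal L$ and $\ell\mid(v_\ell,w_\ell)$;
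2. $\ell v_\ell$ is congruent modulo $\ell$ to a unit multiple of $w_\ell$.

The lattice $\mathcal L$ has $O(1)$ vectors $v$ with $(v,v)=4$. By (7.1), the first case occurs for $O(\log\Delta)$ primes.

Suppose the second case occurs, and let $\mathcal U\subset\mathcal L\otimes\mathbb Q$ be spanned by the corresponding vectors $\ell v_\ell$. A basis chosen among them has Gram determinant at most $(4X^2)^5<\exp(s)$. By $(*)$, some vector $y=\partial^j(\ell v_\ell)$ with $1\le j\le m$ lies outside $\mathcal U$.

Multiply the component of $y$ orthogonal to $\mathcal U$ by that Gram determinant. We obtain $u\in\mathcal L$ with $u\perp\mathcal U$ and $(u,u)\le\Delta^C$. Since $(u,y)>0$ and $y\in\partial\mathcal L$, we have $\partial u\ne0$. Every prime in the second case divides $(u,w_\ell)$, hence divides $\mathcal G(u)$. There are $O(\log\Delta)$ such primes.

*Step 4: conclusion.* Averaging Step 3 over $A$ shows that the proportion of close conjugates is $\ll\log\Delta/|\mathcal P|$.

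If $K^*$ is abelian, then $\mathcal P$ contains the primes up to $X$ that split completely in $K^*$ and do not divide $2p\Delta$. Otherwise $K^*$ has dihedral Galois closure. In that case every unramified prime that is split in $F^*$ and inert in $F$ has a prime of degree one in $K^*$.

In both cases we need primes with prescribed Frobenius in an abelian field of degree at most 4 and conductor at most $\Delta^C$. By (Z), the prime number theorem for its characters has error term $O(X^{7/8}\log^2(\Delta X))$. Thus $|\mathcal P|\gg X/\log X$ once $s\ge C\log\log\Delta$. Integrating over $s$, with $C$ large, gives
$$\mathbb E\,\theta_p\ll\log\log\Delta+\int_{C\log\log\Delta}^\infty e^{-s/40}\log\Delta\,ds\ll\log\log\Delta.\qquad∎$$

## References

- [AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).
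- [BHK] Yu. Bilu, P. Habegger, L. Kühne, *No singular modulus is a unit*, IMRN (2020).
- [Cai] Y. Cai, *Bounding the difference of two singular moduli*, Mosc. J. Comb. Number Theory 10 (2021).
- [Fa] L. Fargues, in L. Fargues, A. Genestier, V. Lafforgue, *L'isomorphisme entre les tours de Lubin–Tate et de Drinfeld*, Progr. Math. 262 (2008).
- [FLL] L. Frey, S. Le Fourn, E. Lorenzo García, *Explicit height estimates for CM curves of genus 2*, arXiv:2311.13403.
- [GL] E. Goren, K. Lauter, *Class invariants for quartic CM fields*, Ann. Inst. Fourier 57 (2007).
- [HMR] S. Herrero, R. Menares, J. Rivera-Letelier, *There are at most finitely many singular moduli that are S-units*, arXiv:2102.05041.
- [HP] P. Habegger, F. Pazuki, *Bad reduction of genus 2 curves with CM jacobian varieties*, Compos. Math. 153 (2017).
- [Li] Y. Li, *Singular units and isogenies between CM elliptic curves*, Compos. Math. 157 (2021).
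- [LRR] E. Lorenzo García, C. Ritzenthaler, F. Rodríguez Villegas, *An arithmetic intersection for squares of elliptic curves with complex multiplication*, arXiv:2412.08738.
- [Mo] L. Mocz, *A new Northcott property for Faltings height*, arXiv:1709.06098.
- [MV] P. Michel, A. Venkatesh, *The subconvexity problem for GL₂*, Publ. Math. IHÉS 111 (2010).
- [OAI] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, preprint, 30 September 2026, github.com/openai/math.
- [Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980).
- [St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).
- [Ste] S. B. Stechkin, *Zeros of the Riemann zeta-function*, Mat. Zametki 8 (1970).
- [SW] P. Scholze, J. Weinstein, *Moduli of p-divisible groups*, Camb. J. Math. 1 (2013).
- [We] A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964).
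- [Yu] X. Yuan, *Arithmetic bigness and a uniform Bogomolov-type result*, arXiv:2108.05625.
- [YZ] X. Yuan, S.-W. Zhang, *On the averaged Colmez conjecture*, Ann. of Math. 187 (2018).
- [Zh] S.-W. Zhang, *Gross–Schoen cycles and dualising sheaves*, Invent. Math. 179 (2010).
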